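\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\usepackage{fullpage}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\BBir}{\mathrm{BBir}}
\newcommand{\BCr}{\mathrm{BCr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\HH}{\mathrm{HH}}
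\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Bijective Cremona transformations in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over a finite field of odd characteristic, every permutation of the rational points of $\bP^n$, $n\geq2$, comes from a Cremona transformation without rational indeterminacy points. For the plane over a non-prime field of characteristic two, only the even permutations do. We show that the second phenomenon occurs in every dimension $n$, over all fields $\bF_{2^m}$ with $m$ larger than a constant depending only on $n$. More generally, over these fields parity extends to a character of the birational automorphism group. This character is independent of the smooth projective model, and is trivial when the structure sheaf has no higher cohomology. The proof combines a refinement of the coherent trace formula with a finiteness theorem that replaces resolution of singularities.
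\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

%--------------------
\section{Introduction}

A birational self-map of a variety $X$ over a field $k$ is a \emph{birational permutation} if neither the map nor its inverse has an indeterminacy point in $X(k)$. These maps form a subgroup $\BBir_k(X)\subset\Bir_k(X)$. For $X=\bP^n$ it is denoted by $\BCr_n(k)$, and its elements are the \emph{bijective Cremona transformations}. Over a finite field, the basic problem is to find the image of the homomorphism
$$
\sigma_q\colon\BCr_n(\bF_q)\longrightarrow\Sym(\bP^n(\bF_q)).
$$
The following is known:
\begin{itemize}
\item $\sigma_q$ is surjective if $q$ is odd and $n\geq2$, and also if $q=n=2$. This is due to Cantat \cite{Can09}; see also \cite[\S2]{ALNZ22}.
\item $\mathrm{Im}(\sigma_q)=\Alt(\bP^2(\bF_q))$ if $q=2^m\geq4$ and $n=2$. This was proved by Asgarli, Lai, Nakahara and Zimmermann \cite{ALNZ22}, and by Genevois, Lonjou and Urech \cite{GLU24}, who treat all smooth projective rational surfaces.
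\end{itemize}
Both proofs of the second statement rest on generators for the plane Cremona group, and no comparable description is available in higher dimension. Our main result determines the image of $\sigma_q$ in each dimension for all but finitely many $q$.

\begin{thm}\label{thm:main}
For every $n\geq2$ there is an integer $m(n)$ such that, whenever $q=2^m$ and $m\geq m(n)$, every element of $\BCr_n(\bF_q)$ is an even permutation of $\bP^n(\bF_q)$. In fact, $\mathrm{Im}(\sigma_q)=\Alt(\bP^n(\bF_q))$.
\end{thm}

The theorem is deduced from a statement about all smooth projective varieties.

\begin{thm}\label{thm:character}
For every $n\geq1$ there is an integer $m(n)$ with the following property. Let $k=\bF_{2^m}$ with $m\geq m(n)$, and let $K$ be the function field of a smooth projective geometrically integral variety of dimension $n$ over $k$. Then there is a homomorphism
$$
\chi_K\colon\Aut(K/k)\longrightarrow\bZ/2\bZ
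$$
such that, for every smooth projective model $X$ of $K$ and every $g\in\BBir_k(X)$, the parity of $g$ on $X(k)$ is $\chi_K(g)$.
\end{thm}

In particular, birational permutations of two smooth projective varieties have the same parity if they are conjugate by an arbitrary birational map. For surfaces this is \cite[Theorem~1.2]{ALNZ22}. The character $\chi_K$ is built from coherent cohomology, which leads to the next result.

\begin{thm}\label{thm:acyclic}
In the situation of Theorem~\ref{thm:character}, suppose that $H^i(X,\cO_X)=0$ for all $i>0$. Then $\chi_K$ is trivial, so every birational permutation of $X$ is even.
\end{thm}

This covers, for example, stably rational varieties and smooth Fano complete intersections.

The parity of a permutation of $X(k)$ is its number of inversions, so it is an invariant of the set of pairs of distinct points. These pairs are counted modulo $2$ by the trace of Frobenius on the cohomology of the ideal of the diagonal in $X\times X$. We refine this trace formula, using the involution of $X\times X$, until it detects parity. To compare two models, we then need a coherent complex on the graph of the birational map whose two direct images are the structure sheaves. A resolution of the graph would provide one. Instead we use the Riemann--Zariski space, which gives a complex that is a priori only quasi-coherent, together with the following theorem.

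\begin{thm}\label{thm:finite}
For every $n$ there is an integer $r(n)$ with the following property. Let $Z$ be a variety of dimension $n$ over $\bF_{2^m}$ or $\overline{\bF}_2$, and let $\rho\colon\RZ(Z)\to Z$ be its Riemann--Zariski space, with structure sheaf $\cO^+$. Then the $r(n)$-th power of Frobenius maps each $R^i\rho_*\cO^+$ into a coherent subsheaf.
\end{thm}

\begin{rmk}
The constant $m(n)$ depends neither on the variety nor on the degree of the map. However, the value given by the proof is very large, and we do not estimate it. For $n\geq3$ we do not settle the finitely many even $q<2^{m(n)}$, and for $n=2$ the results of \cite{ALNZ22,GLU24} are sharper in $q$. Some restriction is necessary, since Theorem~\ref{thm:main} fails for $q=n=2$.
\end{rmk}

\begin{rmk}
We rely on several earlier ideas. The trace formula that we refine is Fulton's \cite{Ful78}, in the categorical form that Kondyrev and Prikhodko \cite{KP20} gave to the Woods Hole formula. Detecting parity by a function $u$ with $u(x,y)+u(y,x)=1$ goes back to Berlekamp \cite{Ber76}, and signs appear as secondary point counts in \cite{Zak22}. The birational invariance of $H^i(X,\cO_X)$ in positive characteristic is due to Chatzistamatiou and R\"ulling \cite{CR11}, and Lemma~\ref{lem:valuation} is in the spirit of \cite{Bar79,EM23}. The closest relative of Theorem~\ref{thm:finite} is Temkin's inseparable local uniformization \cite{Tem13}, in which the exponent of inseparability is not controlled. We obtain a uniform exponent by combining Albanese's method of projections \cite[\S2.5]{Kol07}, de Jong's fibration by curves \cite{dJ96}, and Smith theory \cite[Chapter~III]{Bre72}. A proof of resolution in large characteristic is sketched in \cite{JS26}, and proofs in all characteristics have been announced \cite{Hu26,Tia26}. None of these is used here.
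\end{rmk}

\subsubsection*{Organization of the paper}
Section~\ref{sec:even} shows that all even permutations are realized. Section~\ref{sec:RZ} proves Theorem~\ref{thm:finite}. In Section~\ref{sec:trace} we attach a torsor to the ideal of the diagonal and relate it to parity. In Section~\ref{sec:invariance} we compare two birational models and prove Theorems~\ref{thm:main}--\ref{thm:acyclic}.

Varieties are integral and quasi-projective. A \emph{modification} is a projective birational morphism, and $F$ is the absolute Frobenius.

%--------------------
\section{Realizing even permutations}\label{sec:even}

This section reduces Theorem~\ref{thm:main} to the absence of odd permutations. As in \cite{Can09}, we use the following fact.

\begin{thm}[\cite{KM74}]\label{thm:KM}
Let $n\geq2$. A subgroup of $\Sym(\bP^n(\bF_q))$ containing $\mathrm{PSL}_{n+1}(\bF_q)$ either preserves collinearity or contains $\Alt(\bP^n(\bF_q))$.
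\end{thm}

\begin{prop}\label{prop:alt}
For all $n\geq2$ and all $q$, the image of $\sigma_q$ contains $\Alt(\bP^n(\bF_q))$.
\end{prop}

\begin{proof}
Identify $\bP^n$ with the projective space of the $\bF_q$-algebra $\bF_{q^{n+1}}$. Inversion is a birational involution of $\bP^n$. It is given by the homogeneous polynomial map $u\mapsto\mathrm{Nm}(u)u^{-1}$, which vanishes at no nonzero rational $u$, so it is bijective. Let $u$ generate $\bF_{q^{n+1}}$. The points $1$, $u$, $1+u$ are collinear. Their inverses are not, because after multiplication by $u(1+u)$ they become $u+u^2$, $1+u$, $u$. Now apply Theorem~\ref{thm:KM}.
\end{proof}

%--------------------
\section{Cohomology of Riemann--Zariski spaces}\label{sec:RZ}

We prove Theorem~\ref{thm:finite} in this section, by induction on the dimension. Here $k$ is $\bF_{2^m}$ or $\overline{\bF}_2$. We first treat nodal curves over a base and quotients by groups of bounded order. We then show that every variety has a model which is locally a family of plane curves of bounded degree.

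%----------
\subsection{Small complexes}

The space $\RZ(Z)$ is the inverse limit of the modifications $\pi\colon Z'\to Z$, and $\cO^+$ is the direct limit of their structure sheaves. Its points are the valuation rings of the function field with a center on $Z$, and these rings are the stalks of $\cO^+$. Put
$$
\cP_Z=R\rho_*\cO^+=\varinjlim R\pi_*\cO_{Z'}.
$$
The cohomology sheaves of $\cP_Z$ are quasi-coherent and lie in degrees $0,\dots,\dim Z$. For a modification we have $R\pi_*\cP_{Z'}=\cP_Z$.

A quasi-coherent sheaf $\cM$ with a map $\phi\colon\cM\to F_*\cM$ is \emph{$r$-small} if $\phi^r$ maps it into a coherent subsheaf. Equivalently, the image of $F^{r*}\cM\to\cM$ is coherent. A bounded complex with such a map is $r$-small if its cohomology sheaves are. Theorem~\ref{thm:finite} says that $\cP_Z$ is $r(n)$-small.

\begin{lemma}\label{lem:small}
\begin{enumerate}[label=\textup{(\arabic*)}]
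\item Being $r$-small can be checked \'etale locally, over $\overline k$, or after direct image by a finite morphism. It passes to $\phi$-stable subsheaves and to quotients. An extension of an $r$-small sheaf by an $r'$-small sheaf is $(r+r')$-small.
\item Let $\pi\colon Z'\to Z$ be projective, with $\dim Z'\leq n$. If $\cM$ is an $r$-small complex on $Z'$, then $R\pi_*\cM$ is $(n+1)r$-small.
\item For normal $Z$, the formation of $\cP_Z$ commutes with \'etale base change and with extension of scalars to $\overline k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the definitions. For (2), the sheaves $R^j\pi_*\cH^i(\cM)$ are $r$-small, since $R^j\pi_*$ preserves coherence. They vanish for $j>n$, so the claim follows from the spectral sequence.

For (3), let $Z_1\to Z$ be \'etale and let $Z_1'\to Z_1$ be a modification. By the flattening theorem \cite{RG71}, there is a normal modification $Z'\to Z$ over which the strict transform of $Z_1'$ is flat. This strict transform is finite and birational over the normal scheme $Z_1\times_ZZ'$, hence equal to it. So the modifications $Z_1\times_ZZ'$ are cofinal, and flat base change applies. The case of $\overline k$ follows by passing to the limit.
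\end{proof}

%----------
\subsection{Nodal curves and smooth varieties}

A \emph{nodal curve} is a flat, finitely presented morphism whose geometric fibers are curves with at most ordinary double points. We use semistable reduction in the following form.

\begin{thm}[{\cite{dJ96}, \cite[Theorems~1.1 and~1.5]{Tem10}}]\label{thm:ssr}
Let $S$ be an integral, quasi-compact and quasi-separated scheme. Let $\cC\to S$ be flat and finitely presented, of pure relative dimension one, with smooth generic fiber. Then there are an alteration $S'\to S$, a nodal curve $\cC'\to S'$, and a projective morphism $\cC'\to\cC\times_SS'$ that is an isomorphism on generic fibers.
\end{thm}

The definition of $\cP$ also makes sense over a valuation ring, using blow-ups of nonzero ideals of finite type.

\begin{lemma}\label{lem:valuation}
Let $V$ be a valuation ring of finite rank, let $0\neq a\in V$, and let $\cC\subset\bP^1\times\bP^1\times\Spec V$ be the curve $x_1y_1=ax_0y_0$. Then $\cP_\cC=\cO_\cC$.
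\end{lemma}

\begin{proof}
Since $\cC$ is normal, $\rho_*\cO^+=\cO_\cC$. A blow-up $\pi\colon\cC'\to\cC$ is flat over $V$ with one-dimensional fibers. Hence $R^i\pi_*\cO=0$ for $i\geq2$, and $R^1\pi_*\cO$ is supported on a finite closed set. That set lies in an affine open subset, so every twist of $R^1\pi_*\cO$ by a line bundle is globally generated. The same then holds for $R^1\rho_*\cO^+$.

Let $\cL$ be the pullback of $\cO(-1)$ from the first factor. It has no cohomology on the fibers of $\cC$, so $R\Gamma(\cC,\cL)=0$. The Leray spectral sequence gives
$$
H^0(\cC,R^1\rho_*\cO^+\otimes\cL)=H^1(\RZ(\cC),\cL).
$$
It remains to show that this group vanishes. Note that $\RZ(\cC)=\RZ(\bP^1_V)$. Let $K_0$ be the fraction field of $V$. The cohomology of $\cL\otimes_VK_0$ is that of $\cO(-1)$ on $\bP^1_{K_0}$, which is zero. Therefore
$$
H^1(\RZ(\bP^1_V),\cL)=H^0(\RZ(\bP^1_V),\cL\otimes_VK_0/V).
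$$

Extend $V$ to a valuation ring $\overline V$ of $\overline K_0$. Every valuation ring $W\supset V$ of $K_0(x)$ is the restriction of a valuation ring $\overline W\supset\overline V$ of $\overline K_0(x)$, and the map of stalks $K_0W/W\to\overline K_0\overline W/\overline W$ is injective. So the group on the right injects into the corresponding group for $\overline V$, and we may assume that $K_0$ is algebraically closed.

Every alteration of $\Spec V$ now has a section. By Theorem~\ref{thm:ssr}, nodal modifications of $\bP^1_V$ are cofinal. Their geometric fibers are trees of lines, on which $\cL$ has degree $-1$ on one component and degree $0$ on the others. Thus $\cL$ has no cohomology on these modifications.
\end{proof}

\begin{prop}\label{prop:nodal}
Let $f\colon\cC\to T$ be a nodal curve with smooth generic fiber, where $\cC$ and $T$ are varieties and $T$ is normal. Then $f^*\cP_T\to\cP_\cC$ is an isomorphism. In particular, $\cP_X=\cO_X$ for every smooth variety $X$.
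\end{prop}

\begin{proof}
By Lemma~\ref{lem:small}(3) and the local structure of nodal curves, we may assume that $\cC$ is the curve $x_1y_1=ax_0y_0$ for a nonzero function $a$ on $T$. Consider the map
$$
\RZ(\cC)\longrightarrow\varprojlim_{T'}\cC\times_TT',
$$
where $T'$ runs through the modifications of $T$. Over a point $V\in\RZ(T)$, the stalks of the derived direct image of $\cO^+$ are those of $\cP_{\cC_V}$. By Lemma~\ref{lem:valuation}, this direct image is the structure sheaf. So $\cP_\cC$ is the limit of the direct images of the sheaves $\cO_{\cC\times_TT'}$, which is $f^*\cP_T$ by flat base change.

Induction gives $\cP_{\bA^n}=\cO_{\bA^n}$, and a smooth variety is locally \'etale over $\bA^n$.
\end{proof}

%----------
\subsection{Descent along extensions of bounded degree}

\begin{lemma}\label{lem:smith}
Given $n$, $r$ and $N$, there is an integer $r'$ with the following property. Let $Z$ be a variety of dimension $n$ with function field $K$, and let $Z'$ be its normalization in a normal extension $K'/K$ of degree at most $N$. If $\cP_{Z'}$ is $r$-small, then $\cP_Z$ is $r'$-small.
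\end{lemma}

\begin{proof}
We may assume that $Z$ is affine. Using a Sylow $2$-subgroup of $\Aut(K'/K)$, we split $K'/K$ into at most $N$ steps. Each step is purely inseparable, or separable of odd degree, or Galois of degree two. It suffices to treat one step.

By flattening, the normalizations in $K'$ of the modifications of $Z$ are cofinal among the modifications of $Z'$. So the cohomology of $\RZ(Z')$ is that of a sheaf $\cO'$ on $\RZ(Z)$, whose stalk at $V$ is the integral closure of $V$ in $K'$. All cohomology below is taken on $\RZ(Z)$ and vanishes in degrees above $n$.

If $K'/K$ is purely inseparable of degree $2^e$, then $F^e\colon\cO^+\to\cO^+$ factors through $\cO'$, and we can take $r'=r+e$. If it is separable of odd degree, the trace splits $\cO^+\to\cO'$, and we can take $r'=r$.

Let $K'/K$ be Galois of degree two, and let $\cN=\Tr(\cO')$. This is an $F$-stable ideal of $\cO^+$. There are exact sequences, compatible with $F$,
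\begin{gather*}
0\to\cO^+\to\cO'\xrightarrow{\Tr}\cN\to0,\\
0\to\cN\to\cO'\xrightarrow{(\Tr,\,\mathrm{pr})}\cN\oplus\cO'/\cN\cO'\to\cN/\cN^2\to0.
\end{gather*}
In the second one, the last map is $(u,a)\mapsto u+\Tr(a)$. Exactness follows from $\Tr(\cN\cO')=\cN^2$, and from $\cO^+\cap\cN\cO'=\cN$, which holds by faithful flatness of the stalks.

Frobenius is zero on $\cN/\cN^2$. So if $H^{i+1}(\cN)$ is $s$-small, the second sequence shows that $H^i(\cN)\oplus H^i(\cO'/\cN\cO')$ is $(r+s+1)$-small. By descending induction, every $H^i(\cN)$ is $(n+1)(r+1)$-small. The first sequence completes the proof.
\end{proof}

%----------
\subsection{Models with bounded singularities}

In this subsection $k$ is algebraically closed, and $k\{x_1,\dots,x_n\}$ denotes the henselization of $\bA^n$ at the origin. We begin with a variant of an argument of Keeler \cite{Kee08}.

\begin{lemma}\label{lem:adjoint}
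Let $Y$ be a normal projective variety of dimension $n$, let $\psi\colon Y\to\bP^M$ be a generically finite morphism, and let $H=\psi^*\cO(1)$. Let $E_1,\dots,E_s$ be prime divisors not contracted by $\psi$. Then $H^0(Y,\omega_Y((n+2)H))$ has a basis $\eta_0,\eta_1,\dots$ such that
\begin{itemize}
\item $\eta_0$ does not vanish along any $E_i$, and
\item the semi-local ring $\bigcap_i\cO_{Y,E_i}$ is a localization of $k[\eta_1/\eta_0,\eta_2/\eta_0,\dots]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\xi_i$ be the generic point of $\psi(E_i)$, and let $\mathcal G=\psi_*\omega_Y$. Over $\xi_i$ the morphism $\psi$ is finite and $Y$ is smooth. So the trace of Frobenius $F^e_*\mathcal G\to\mathcal G$ is surjective at $\xi_i$. For $1\leq j\leq n$ and $e\gg0$, Serre vanishing gives
$$
H^j\big((F^e_*\mathcal G)(n+1-j)\big)=H^j\big(\mathcal G(2^e(n+1-j))\big)=0.
$$
Hence $(F_*^e\mathcal G)(n+1)$ is $0$-regular, and $\mathcal G(n+1)$ is generated by global sections at each $\xi_i$.

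Take $\eta_0=t_0\eta$, where $t_0$ is a general linear form and $\eta$ is a general section of $\mathcal G(n+1)$. The ring $k[\eta_j/\eta_0]$ contains $t/t_0$ for all linear forms $t$, and $\eta'/\eta$ for all sections $\eta'$ of $\mathcal G(n+1)$. After inverting the polynomials in the $t/t_0$ that are nonzero at all $\xi_i$, it therefore contains every function that is regular above the $\xi_i$. This proves the claim.
\end{proof}

Fix a normal projective variety $Z$ of dimension $n\geq2$ and a very ample divisor $L$ on it. Call a subspace $W\subset H^0(Z,NL)$ \emph{birational} if it maps $Z$ birationally onto its image $Z_W$. Let $Y=Y_W$ be the normalization of $Z_W$, let $H$ be the hyperplane class, and let $D\subset Y$ be the strict transform of a general member of $|L|$. Put
$$
d(W)=H^n,\qquad\kappa(W)=(K_Y+(n+2)H)\cdot H^{n-1},\qquad\ell(W)=D\cdot H^{n-1}.
$$
These integers can be computed on any normal modification of $Y$. They are non-negative; for $\kappa$ this follows from Lemma~\ref{lem:adjoint}.

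Let $z\in Z_W$ be a closed point and let $W_z\subset W$ be the corresponding hyperplane. Assume that $W_z$ is birational. Let $\mathfrak a\subset\cO_Y$ be its base ideal, which is cosupported on the finite fiber over $z$. Let $\widetilde Y\to Y$ be the normalized blow-up of $\mathfrak a$, and write $\mathfrak a\cO_{\widetilde Y}=\cO(-E)$ with $E=\sum a_iE_i$. The divisor $H'=H-E$ is generated by $W_z$ and is ample on $E$. For an effective divisor $B$ on $Y$ with strict transform $\widetilde B$, set
$$
\mu(B)=B\cdot H^{n-1}-\widetilde B\cdot H'^{\,n-1}=\widetilde B\cdot E\cdot H'^{\,n-2}\geq0.
$$
This number vanishes exactly when $B$ misses the fiber over $z$.

Apply Lemma~\ref{lem:adjoint} to $\widetilde Y$, $H'$ and the $E_i$. Let $D_0\subset Y$ be the image of the zero divisor of $\eta_0$. That zero divisor contains no $E_i$, so
\begin{equation}\label{eq:drops}
d(W)-d(W_z)=E\cdot H'^{\,n-1}=:e,\qquad
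\kappa(W)-\kappa(W_z)=\mu(D_0),\qquad
\ell(W)-\ell(W_z)=\mu(D).
\end{equation}

\begin{lemma}\label{lem:albanese}
Let $C=4(n+3)\,n!$. There is a birational subspace $W$ such that $Y_W\to Z$ is a morphism and, for every closed point $z\in Z_W$, the subspace $W_z$ is birational, $e\leq C$ and $\mu(D_0)\leq C$.
\end{lemma}

\begin{proof}
Let $N$ be large and let $W_0=H^0(Z,NL)$. Every subspace $W$ with $\dim W>\frac23\dim W_0$ is birational. Indeed, for nonzero $u,u'\in H^0(Z,L)$, the subspaces $uW$ and $u'W$ of $H^0(Z,(N+1)L)$ meet nontrivially for dimension reasons. So $u/u'$ is a ratio of elements of $W$.

Put $\Psi=d+\kappa+(C+1)\ell\geq0$. Then
$$
\Psi(W_0)=(n+3)L^nN^n+O(N^{n-1}),\qquad\dim W_0=\frac{L^nN^n}{n!}+O(N^{n-1}).
$$
Starting from $W_0$, replace $W$ by $W_z$ as long as there is a point $z$ for which this lowers $\Psi$ by more than $C$. There are at most $\Psi(W_0)/C=(\frac14+o(1))\dim W_0$ steps. So all subspaces that occur are birational, and so are their hyperplanes.

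When the process stops, \eqref{eq:drops} gives $e\leq C$, $\mu(D_0)\leq C$ and $\mu(D)=0$ for every $z$. The last equality says that $D$ misses the fiber over $z$. Since $Y$ is normal, $Y\dashrightarrow Z$ is regular along that fiber.
\end{proof}

\begin{lemma}\label{lem:discriminant}
In the situation of Lemma~\ref{lem:albanese}, let $R$ be the product of the henselian local rings of $Y$ at the points over $z$. Then $R$ is the normalization of $k\{x_1,\dots,x_n\}[y]/(f)$, where $f$ is monic in $y$ of degree at most $C$, and the discriminant of $f$ has order at most $2(n+1)C^2(C+1)$ at the origin.
\end{lemma}

\begin{proof}
Choose $x_1,\dots,x_n\in\mathfrak aR$ generating $\cO(-E)$ along $E$. Then $R$ is finite over $k\{x\}$, and $\widetilde Y_R=\widetilde Y\times_Y\Spec R$ is finite over the blow-up of the origin in $\Spec k\{x\}$. By the projection formula, $R$ has rank $e$, and the direct image of $D_0$ has multiplicity $\mu(D_0)$. Let $h\in k\{x\}$ be an equation of this direct image.

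Put $v_i=\ord_{E_i}/a_i$ and $w_j=\eta_j/\eta_0$, so that $w_0=1$. The poles of $w_j$ on $Y$ are bounded by $D_0$, so $hw_j\in R$. Define
$$
\theta=(x_1h)^2,\qquad u_j=\theta w_j\in\mathfrak a^2R.
$$
Then $d\theta=0$, and $v_i(\theta)\leq c:=2(C+1)$ for all $i$.

\emph{Choice of the projection.} Let $\widetilde R$ be the semi-local ring of $\widetilde Y_R$ at the $E_i$. By Lemma~\ref{lem:adjoint}, a localization of $k[w_j]$ is dense in $\widetilde R$, and the $dw_j$ generate the free module $\Omega_{\widetilde R/k}$. Put
$$
x_l'=x_l+\sum\nolimits_jc_{lj}u_j,\qquad c_{lj}\in k.
$$
The form $dx_1'\wedge\dots\wedge dx_n'$ is a polynomial in the $c_{lj}$, and its coefficients include all the forms $\theta^n\,dw_{j_1}\wedge\dots\wedge dw_{j_n}$. For a general choice of the $c_{lj}$, it therefore has $v_i\leq nc$ for every $i$.

The $x_l'$ still generate $\cO(-E)$ along $E$. So $R$ is finite of rank $e$ over $\Lambda=k\{x'\}$, and it is generically \'etale over $\Lambda$. Let $\nu$ be the order of vanishing at the origin, with valuation ring $\cO_\nu$. The ring $\widetilde R$ is finite over $\cO_\nu$, and the $v_i$ are the extensions of $\nu$. The bound above shows that $\Omega_{\widetilde R/\cO_\nu}$ is killed by $(x_1')^{nc}$.

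\emph{Choice of a primitive element.} Extend $\nu$ to an algebraic closure of the fraction field of $\Lambda$, with valuation ring $\overline\cO$. There are exactly $e$ homomorphisms $\widetilde R\to\overline\cO$ over $\cO_\nu$. Let $\tau\neq\tau'$ be two of them, and let $J\neq0$ be the ideal generated by the image of $\tau-\tau'$. This ideal is finitely generated, hence principal. The map $\tau-\tau'\colon\widetilde R\to J/J^2$ is an $\cO_\nu$-derivation whose image generates $J/J^2$. Hence $(x_1')^{nc}$ kills $J/J^2$, that is, $\nu(J)\leq nc$. By density, $\nu(\tau w_j-\tau'w_j)\leq nc$ for some $j$. The identity
$$
\tau(\theta)\,(\tau w_j-\tau'w_j)=(\tau u_j-\tau'u_j)-(\tau u_0-\tau'u_0)\,\tau'w_j
$$
shows that $\nu(\tau u-\tau'u)\leq(n+1)c$ for $u=u_0$ or $u=u_j$.

A general linear combination $y$ of the $u_j$ satisfies this inequality for all pairs $\tau\neq\tau'$ at once. Its characteristic polynomial $f$ over $\Lambda$ has the required properties.
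\end{proof}

\begin{prop}\label{prop:bounded}
There is an integer $\delta=\delta(n)$ such that every normal projective variety of dimension $n$ has a normal modification $Y$ with the following property. Each singular closed point of $Y$ has an \'etale neighborhood in common with the normalization of an integral hypersurface $\cC\subset T\times\bP^2$. Here $T$ is a smooth variety of dimension $n-1$, and the generic fiber of $\cC\to T$ is a geometrically reduced curve of degree at most $\delta$.
\end{prop}

\begin{proof}
Take $Y$ and $f$ as in Lemmas~\ref{lem:albanese} and~\ref{lem:discriminant}. Let $\Lambda=k\{x_1,\dots,x_n\}$, and let $\Delta\in\Lambda$ be the discriminant of $f$, of order $\beta$. At a singular point $\beta>0$. After a linear change of coordinates, $\Delta$ has order $\beta$ on the $x_n$-axis. Then $\Lambda/(\Delta^3)$ is generated over $k\{x_1,\dots,x_{n-1}\}$ by the $x_n^i$ with $i<3\beta$. So $f$ is congruent modulo $\Delta^3$ to a polynomial
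$$
f_1\in k\{x_1,\dots,x_{n-1}\}[x_n,y]
$$
that is monic of the same degree in $y$ and has degree less than $3\beta$ in $x_n$.

In $B=\Lambda[y]/(f)$, the element $f'(y)$ divides $\Delta$. Hence $f_1'(y)$ is a unit times $f'(y)$, and $f_1(y)\in f_1'(y)^2\Delta B$. By Newton's lemma, $f_1$ has a root $y_1\in y+\Delta B$. The resulting map $\Lambda[y]/(f_1)\to B$ is surjective by Nakayama's lemma. It is an isomorphism, since both sides are free of the same rank.

The coefficients of $f_1$ are functions on some \'etale neighborhood $T$ of the origin in $\bA^{n-1}$, and its discriminant is nonzero. We take for $\cC$ the closure of the appropriate component of $\{f_1=0\}\subset T\times\bA^2$.
\end{proof}

%----------
\subsection{Proof of the finiteness theorem}

\begin{lemma}\label{lem:boundedssr}
For every $\delta$ there is an integer $N$ with the following property. Let $\cC\to T$ be as in Proposition~\ref{prop:bounded}. Then there are a normal variety $T'$ of dimension $\dim T$, a nodal curve $\cC'\to T'$ with smooth generic fiber, and a projective alteration $\cC'\to\cC$ such that $k(\cC')/k(\cC)$ is a normal extension of degree at most $N$.
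\end{lemma}

\begin{proof}
Let $B$ be a closed subvariety of the space of plane curves of some degree at most $\delta$, and suppose that its general member is reduced. After a finite extension of $k(B)$, the normalization of the generic curve is smooth. Choose a projective model of this normalization mapping to $\bP^2$, flatten it, and apply Theorem~\ref{thm:ssr}. We obtain a projective alteration $B'\to B$ and a projective nodal curve over $B'$ with a morphism to $\bP^2$. Over some dense open subset $B^\circ\subset B$, the alteration is finite and flat, and the geometric fibers of the nodal curve are the normalizations of the corresponding plane curves. By noetherian induction, finitely many such sets $B^\circ$ cover the locus of reduced curves of degree at most $\delta$.

The generic point of $T$ maps to one of these sets. It lifts to $B'$ over a normal extension $L_0/k(T)$ whose degree is bounded in terms of $\delta$. Choose a normal projective alteration $T'\to T$, with function field $L_0$, which maps to $B'$. Let $\cC'$ be a connected component of the pullback of the nodal curve to $T'$. It is normal, it maps onto $\cC$, and its function field is a compositum of $k(\cC)$ and $L_0$.
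\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By Lemma~\ref{lem:small}, we may assume that $k$ is algebraically closed and that $Z$ is normal and projective. For $n\leq1$ we can take $r(n)=0$. Let $n\geq2$, and assume that $r(n-1)$ exists.

Consider $\cC$ and $\cC'\to T'$ as in Lemma~\ref{lem:boundedssr}, with $\delta=\delta(n)$. By Proposition~\ref{prop:nodal}, $\cP_{\cC'}$ is the pullback of $\cP_{T'}$, so it is $r(n-1)$-small. The variety $\cC'$ is a modification of the normalization of $\cC$ in $k(\cC')$. By Lemmas~\ref{lem:small}(2) and~\ref{lem:smith}, $\cP_\cC$ is therefore $r'$-small, where $r'$ depends only on $n$.

Let $Y\to Z$ be given by Proposition~\ref{prop:bounded}. Since smallness is \'etale local, $\cP_Y$ is $r'$-small near the singular points of $Y$. It equals $\cO_Y$ on the smooth locus. Hence $\cP_Z$ is $(n+1)r'$-small.
\end{proof}

%--------------------
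\section{Parity as a secondary trace}\label{sec:trace}

From now on $k=\bF_{2^m}$, and $G=\{1,\iota\}$ is the group of order two. The aim of this section is to attach a $k$-torsor to the ideal of the diagonal, in such a way that automorphisms act on it through their parity.

A \emph{category} will mean an $\bF_2$-linear stable $\infty$-category. Functors are derived, $\Hom$ is the mapping complex, and $\pi_i=H^{-i}$. Group actions and equivariant maps are homotopy coherent. For a complex $E$ with a $G$-action, the Tate construction $E^{tG}$ is the cone of the norm map $E_{hG}\to E^{hG}$. We will use the following standard fact twice.

\begin{lemma}\label{lem:ghost}
In a category with a $t$-structure, consider objects whose cohomology lies in a fixed range of $N$ consecutive degrees. A composite of $N$ maps between such objects, each of them zero on cohomology, is zero.
\end{lemma}

\begin{proof}
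Let $j$ be the top degree. By induction on $i$, the composite of the first $i$ maps factors through the truncation $\tau^{\leq j-i}$ of its target.
\end{proof}

%----------
\subsection{Traces of Frobenius}

For a small category $\sA$ with an exact endofunctor $\Phi$, the Hochschild homology
$$
\HH(\sA,\Phi)=\int^{M\in\sA}\Hom(M,\Phi M)
$$
is the trace of $\Phi$ on $\mathrm{Ind}(\sA)$. We need three properties.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} A functor $f\colon\sA\to\sA'$ with a natural transformation $f\Phi\to\Phi'f$ induces a map on $\HH$, and this construction is a functor of $\infty$-categories. The maps $\tr\colon\Hom(M,\Phi M)\to\HH(\sA,\Phi)$ are natural. See \cite{HSS17,HNS24}.

\item\label{H2} If $\sA\subset\sB$ is a thick subcategory preserved by $\Phi$, there is a cofiber sequence
$$
\HH(\sA,\Phi)\to\HH(\sB,\Phi)\to\HH(\sB/\sA,\Phi).
$$
Indeed, let $i$ and $p$ be the inclusion and the projection on Ind-categories, with right adjoints $i^r$ and $p^r$. Take traces in the cofiber sequence $\Phi ii^r\to\Phi\to\Phi p^rp$ and use cyclic invariance. Compare \cite[Theorem~3.4]{HSS17}.

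\item\label{H3} Let $W$ be smooth over $k$, and let $\Perf_B(W)$ be the category of perfect complexes supported on a closed subset $B$. Then
$$
\HH(\Perf_B(W),F^m_*)=k^{B(k)},
$$
concentrated in degree zero. For $x\in B(k)$ and $c\in k$, the trace of multiplication by $c$ on the skyscraper sheaf $k(x)$ is $c$ times the basis vector of $x$.
\end{enumerate}

To check \ref{H3}, take first $B=W$. The trace of $F^m_*$ is the complex of functions on the derived fixed locus of $F^m$ \cite{KP20}. Since $dF^m=0$, this locus is the reduced finite scheme $W(k)$. The derived fiber at $x$ gives a map from $\HH$ to $k$. It sends the class of $(k(y),c)$ to $c$ if $y=x$ and to $0$ otherwise, because $F$ acts as zero on $\mathrm{Tor}_j(k(x),k(x))$ for $j>0$. Counting dimensions gives the claim. The general case follows from \ref{H2}.

We call the sum $k^{B(k)}\to k$ the \emph{standard augmentation}. Evaluating on skyscraper sheaves shows that it is compatible with
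\begin{itemize}
\item direct image by a morphism that is proper on $B$,
\item restriction to an open subset containing $B(k)$, and
\item derived restriction to the finite scheme $W(k)$.
\end{itemize}
The first of these is Fulton's trace formula.

%----------
\subsection{The torsor of a system}

A \emph{system} $\mathbf s=(\sA,\Phi,M,\phi)$ consists of a small category, an exact endofunctor, an object and a map $\phi\colon M\to\Phi M$, together with an action of $G$ on all these data. A morphism of systems is an equivariant functor as in \ref{H1}, with an equivariant identification of the image of $(M,\phi)$ with $(M',\phi')$. Put
$$
E^a=\Hom(M,\Phi^aM),\qquad\HH(\mathbf s)=\HH(\sA,\Phi^m).
$$
Composition with $\Phi^a(\phi)$ makes $(E^a)_{a\geq0}$ a tower of complexes with $G$-action. We write $\phi^a$ for the image of the identity in $E^a$.

A tower of complexes with $G$-action is \emph{$b$-nil} if every map $E^a\to E^{a+b}$ is zero on the homotopy groups of the Tate constructions. A system is $b$-nil if its tower is. An \emph{augmentation} of $\mathbf s$ is an equivariant map $\varepsilon\colon\HH(\mathbf s)\to k$, where $G$ acts trivially on $k$.

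Let $\mathbf s$ be $b$-nil with $m\geq3b$, and let $\varepsilon$ be an augmentation. Let $\cH^a$ be the space of ways to write $\phi^a$ as a norm, that is, the homotopy fiber over $\phi^a$ of
$$
\Omega^\infty(E^a)_{hG}\longrightarrow\Omega^\infty(E^a)^{hG}.
$$
It is nonempty when $\phi^a$ vanishes in $\pi_0(E^a)^{tG}$, and it is then a torsor under $\Omega^{\infty+1}(E^a)^{tG}$. The nil condition therefore gives:
\begin{itemize}
\item $\cH^b$ is nonempty;
\item $\cH^b$ maps into a single component $\cH^{2b}_0$ of $\cH^{2b}$;
\item $\cH^{2b}_0\to\cH^m$ is trivial on fundamental groups.
\end{itemize}
The complex $k_{hG}=\bigoplus_{i\geq0}k[i]$ projects onto $k[1]$. The composite
$$
\cH^m\to\Omega^\infty(E^m)_{hG}\xrightarrow{\varepsilon\circ\tr}\Omega^\infty k_{hG}\to\Omega^\infty(k[1])=K(k,1)
$$
classifies a local system of $k$-torsors. Its pullback to $\cH^{2b}_0$ has no monodromy. We define $\cT(\mathbf s,\varepsilon)$ to be the $k$-torsor of sections of this pullback. It has the following properties by construction.

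\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} A morphism $f\colon\mathbf s\to\mathbf s'$ of $b$-nil systems, together with an equivariant homotopy $\varepsilon\simeq\varepsilon'\circ\HH(f)$, induces an isomorphism $\cT(\mathbf s,\varepsilon)\to\cT(\mathbf s',\varepsilon')$. This is compatible with composition.
\item\label{T2} A self-homotopy of $\varepsilon$, that is, an equivariant map $\omega\colon\HH(\mathbf s)\to k[-1]$, acts on $\cT(\mathbf s,\varepsilon)$ as translation by
$$
\omega_{hG}(\tr\,h)\in\pi_1(k_{hG})=k.
$$
Here $h\in\pi_0(E^m)_{hG}$ is the image of any point of $\cH^b$.
\end{enumerate}
If $\HH(\mathbf s)$ is concentrated in degree zero, the homotopy in \ref{T1} is unique when it exists. When the augmentation is the standard one, we write simply $\cT(\mathbf s)$.

%----------
\subsection{The ideal of the diagonal}

Let $Z\to W$ be a projective morphism of varieties over $k$, with $\dim Z=n$. For a modification $Z'$ of $Z$, let $\pi\colon Z'\to W$ be the composite, and let $I_{Z'}\subset\cO_{Z'\times Z'}$ be the ideal of the diagonal. Define
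$$
\cI_W=\varinjlim_{Z'}R(\pi\times\pi)_*I_{Z'}.
$$
This complex on $W\times W$ has a Frobenius map $\phi\colon\cI_W\to F_*\cI_W$, and it is equivariant for the involution $\iota$ exchanging the factors. Let $\cP$ be the direct image of $\cP_Z$ on $W$. The K\"unneth formula gives an equivariant triangle
\begin{equation}\label{eq:triangle}
\cI_W\to\cP\boxtimes\cP\to\Delta_*\cP.
\end{equation}
If $W$ is smooth and $Z\to W$ is birational, then $\cI_W=I_W$ by Proposition~\ref{prop:nodal}.

\begin{lemma}\label{lem:nil}
There is an integer $b=b(n)\geq2n$ such that the tower $\Hom(\cI_W,F^a_*\cI_W)$ is $b$-nil whenever $W$ is smooth of dimension at most $2n$.
\end{lemma}

\begin{proof}
If two terms in a cofiber sequence of towers are $b$-nil and $b'$-nil, the third is $(b+b')$-nil. Below, ``nil'' means $b$-nil for some $b$ depending only on $n$.

\emph{Step 1: for every $G$-stable open $O\subset W\times W$, the tower $R\Gamma(O,F^a_*\cI_W)$ is nil.}
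Let $\Spec A$ be an open subset of some $Z'$. Since $k$ is perfect, an invariant element $u\in A\otimes_kA$ has the form $s\otimes s+v+\iota v$. If $u$ lies in the ideal $I$ of the diagonal, then $s^2=0$, so $s=0$. In that case $u^2=uv+\iota(uv)$ is the norm of an element of $I$.

Hence $F$ kills the Tate cohomology sheaves of $I_{Z'}$ on $(Z'\times Z')/G$. This quotient has dimension $2n$. By the hypercohomology spectral sequence, $F^{2n+1}$ kills the Tate cohomology of the complex of derived sections of $I_{Z'}$ over the preimage of $O$. The Tate construction commutes with filtered colimits of complexes in a fixed range of degrees, which proves the claim.

\emph{Step 2: for every $\bF_2[G]$-module $N$, the tower $\Hom(N\otimes\cO_O,F^a_*\cI_W|_O)$ is nil.}
The module $N$ is a direct sum of trivial and free modules. Free modules contribute nothing to the Tate construction, and that construction commutes with products of complexes in a fixed range of degrees. So this follows from Step~1.

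\emph{Step 3: the lemma holds if $W=\Spec R$ has \'etale coordinates $x_1,\dots,x_d$.}
The ring $R$ has global dimension at most $2n$, so $\cP$ is represented by a complex of projective modules in degrees $-2n,\dots,n$. After adding contractible complexes, we may take these modules to be free. Then $\cP\boxtimes\cP$ is a complex of at most $6n+1$ terms of the form $N\otimes\cO_{W\times W}$, and $\Delta_*\cP$ is a complex of at most $3n+1$ direct sums of copies of $\cO_\Delta$.

The functions $x_i\otimes1+1\otimes x_i$ are $G$-invariant. Their Koszul complex resolves the structure sheaf of $W\times_{\bA^d}W$, of which $\cO_\Delta$ is an equivariant direct summand. So $\cO_\Delta$ is a summand of a complex of at most $2n+1$ terms of the form $N\otimes\cO_{W\times W}$. Now use Step~2 and \eqref{eq:triangle}.

\emph{Step 4: the general case.}
Any finite set of closed points of $W$ lies in an affine open subset with \'etale coordinates. So we can cover $W\times W$ by at most $4n+1$ products $W_i\times W_i$ of such open subsets, lowering the dimension of the complement at each step. Intersections of the $W_i$ are of the same kind. The lemma follows from Step~3 and the \v{C}ech resolution.
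\end{proof}

%----------
\subsection{The torsor of the set of rational points}

Fix $b=b(n)$ as in Lemma~\ref{lem:nil}, and assume that $m\geq3b$. Let $U$ be a smooth variety of dimension $n$, let $S=U(k)$, and let $i\colon S\times S\to U\times U$ be the inclusion. Consider the system
$$
\mathbf S=\big(\Perf(S\times S),F_*,Li^*I_U,\phi\big)
$$
with its standard augmentation. It depends only on the local rings of $U$ at the points of $S$.

\begin{prop}\label{prop:sign}
The system $\mathbf S$ is $b$-nil. Let $g$ be a birational self-map of $U$ that permutes $S$ and is a local isomorphism at each point of $S$. Then $g$ acts on $\cT(\mathbf S)$ as translation by its parity on $S$, regarded as an element of $\bF_2\subset k$.
\end{prop}

\begin{proof}
The system is the product of its diagonal part and its off-diagonal part, and the torsor is the sum of the corresponding torsors. We treat the two parts separately.

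At a diagonal point $x$, the cohomology of $Li^*I_U$ in degree $-j$ is $\mathrm{Tor}_{j+1}(\cO_\Delta,k(x))$, for $0\leq j<n$. The Koszul resolution of $\cO_\Delta$ shows that Frobenius acts as zero on these groups. So for the diagonal part, $E^a\to E^{a+1}$ is zero on cohomology. By Lemma~\ref{lem:ghost}, $E^a\to E^{a+b}$ is equivariantly null. In particular, this part is $b$-nil.

It also follows that $\cH^b$ maps into the component of $0$ in $\Omega^\infty(E^{2b})_{hG}$, and that the local system has no monodromy on this component. The torsor is thus identified with the fiber over $0$, which is $k$. This identification is canonical, so $g$ acts trivially on the diagonal part.

Let $S^{(2)}$ be the set of ordered pairs of distinct points of $S$. For the off-diagonal part, each $E^a$ is the free $\bF_2[G]$-module $E=k^{S^{(2)}}$, and $\phi^a$ is the constant function $1$. So the Tate constructions vanish, and the spaces $\cH^a$ are contractible. Represent $E_{hG}$ by the complex
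$$
\cdots\to E\xrightarrow{1+\iota}E\xrightarrow{1+\iota}E.
$$
The map $E_{hG}\to k[1]$ is the sum of the coordinates on the term of degree $-1$. Every function $u$ with $u+\iota u=1$ gives a point of the torsor. If $u'$ is another such function and $u+u'=v+\iota v$, the two points differ by $\sum v$. This is the sum of $u+u'$ over unordered pairs.

Now order $S$, and let $u$ be the indicator function of $\{x<y\}$. The points defined by $u$ and $g_*u$ differ by the number of inversions of $g$.
\end{proof}

%--------------------
\section{Birational invariance of parity}\label{sec:invariance}

In this section we prove the main theorems. Let $K$ be as in Theorem~\ref{thm:character}, and set
$$
b=b(n),\qquad c=2r(n)(2n+2),\qquad m(n)=3b+c.
$$
We assume throughout that $m\geq m(n)$.

The complex
$$
A_K=\varinjlim_ZR\Gamma(Z\times Z,I_Z),
$$
where $Z$ runs through the projective models of $K$, depends only on $K$. By Proposition~\ref{prop:nodal} and \eqref{eq:triangle}, it equals $R\Gamma(X\times X,I_X)$ for every smooth projective model $X$. In particular, it is perfect. For an open subset $U\subset X$ containing $X(k)$, consider the systems
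\begin{gather*}
\mathbf K=(\Perf(k),F_*,A_K,\phi),\qquad
\mathbf X=(\Perf(X\times X),F_*,I_X,\phi),\\
\mathbf U=(\Perf(U\times U),F_*,I_U,\phi),
\end{gather*}
and the system $\mathbf S$ of the previous section. They are $b$-nil by Lemma~\ref{lem:nil} and Proposition~\ref{prop:sign}. Direct image and restriction define morphisms
$$
\mathbf K\longleftarrow\mathbf X\longrightarrow\mathbf U\longrightarrow\mathbf S
$$
that respect the standard augmentations. By \ref{T1}, they give an isomorphism of torsors
$$
\lambda_X\colon\cT(\mathbf K)\xrightarrow{\ \sim\ }\cT(\mathbf S),
$$
which does not depend on $U$.

%----------
\subsection{Comparing two models}

Let $X$ and $Y$ be smooth projective models of $K$. Let $P=X\times Y$, and let $Z\subset P$ be the closure of the graph of the birational map between them. The complex $\cI_P$ is supported on $Z\times Z$. Its direct images on $X\times X$ and $Y\times Y$ are $I_X$ and $I_Y$. We do not know that $\cI_P$ is coherent, but the following lemma is a sufficient substitute.

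\begin{lemma}\label{lem:compact}
The map $\phi^c\colon\cI_P\to F^c_*\cI_P$ factors equivariantly through an object of $\Perf_{Z\times Z}(P\times P)$.
\end{lemma}

\begin{proof}
Write $r=r(n)$. By Theorem~\ref{thm:finite} and \eqref{eq:triangle}, $\cI_P$ is $2r$-small. By definition it is a filtered colimit of equivariant complexes $Q_\alpha\in\Perf_{Z\times Z}(P\times P)$, compatibly with Frobenius. Let $\cJ_\alpha$ be the cone of $Q_\alpha\to\cI_P$. These cones are $2r$-small, their cohomology lies in degrees $-1,\dots,2n$, and their colimit is zero.

Every coherent subsheaf of $\cH^i(\cJ_\alpha)$ dies in some $\cH^i(\cJ_\beta)$. So for each $\alpha$ there is a $\beta$ such that $\cJ_\alpha\to F^{2r}_*\cJ_\beta$ is zero on cohomology. We compose $2n+2$ such maps and apply Lemma~\ref{lem:ghost} in the equivariant derived category. This gives an index $\gamma$ for which $\cI_P\to F^c_*\cJ_\gamma$ is null. Hence $\phi^c$ factors through $F^c_*Q_\gamma$.
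\end{proof}

\begin{prop}\label{prop:compare}
Suppose that $X$ and $Y$ have a common open subset $U$ that contains all rational points of both. Then $\lambda_X=\lambda_Y$.
\end{prop}

\begin{proof}
Let $\sA=\Perf_{Z\times Z}(P\times P)$. Let $\sB$ be the thick subcategory of the derived category of $P\times P$ generated by $\sA$ and the objects $F_*^a\cI_P$ for $a\geq0$. Consider the system
$$
\mathbf Z=(\sB,F_*,\cI_P,\phi).
$$
Let $P_U=U\times U\subset P$. The intersection $Z_U=Z\cap P_U$ is the diagonal copy of $U$, and it is the full preimage of $U$ under each of the projections $Z\to X$ and $Z\to Y$. Restriction gives a morphism from $\mathbf Z$ to
$$
\mathbf V=\big(\Perf_{Z_U\times Z_U}(P_U\times P_U),F_*,\cI_{P_U},\phi\big).
$$
Both $\mathbf Z$ and $\mathbf V$ are $b$-nil by Lemma~\ref{lem:nil}.

The two projections $P_U\to U$ induce morphisms $p_1,p_2\colon\mathbf V\to\mathbf U$. These have a common section, namely direct image along the diagonal. By \ref{T1}, they induce the same isomorphism of torsors. So $\lambda_Y^{-1}\lambda_X$ is the automorphism of $\cT(\mathbf K)$ obtained by going around the loop
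\begin{equation}\label{eq:loop}
\mathbf K\longleftarrow\mathbf X\longrightarrow\mathbf U\xleftarrow{\ p_1\ }\mathbf V\xrightarrow{\ p_2\ }\mathbf U\longleftarrow\mathbf Y\longrightarrow\mathbf K.
\end{equation}

The system $\mathbf Z$ maps compatibly to every term of \eqref{eq:loop}, by direct image and restriction. Pull back the standard augmentations to $\mathbf Z$. Each arrow of \eqref{eq:loop} gives a homotopy between two of these pullbacks. The whole loop gives a self-homotopy of the augmentation coming from $\mathbf K$, that is, an equivariant map
$$
\omega\colon\HH(\sB,F^m_*)\to k[-1].
$$
By \ref{T1} and \ref{T2}, $\lambda_Y^{-1}\lambda_X$ is translation by $\omega_{hG}(\tr\,h)$, where $h\in\pi_0(E^m)_{hG}$ comes from $\pi_0(E^b)_{hG}$. We show that this element vanishes.

By Lemma~\ref{lem:compact}, $\phi^c$ is equivariantly null in $\sB/\sA$. Since $m-b\geq c$, the image of $\tr\,h$ in $\pi_0\HH(\sB/\sA,F_*^m)_{hG}$ is zero. By \ref{H2}, $\tr\,h$ therefore comes from $\pi_0\HH(\sA,F^m_*)_{hG}$. On the other hand, $\HH(\sA,F_*^m)$ is concentrated in degree zero by \ref{H3}, so every equivariant map from it to $k[-1]$ is null. Hence $\omega_{hG}(\tr\,h)=0$.
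\end{proof}

%----------
\subsection{Non-existence of odd permutations}

\begin{proof}[Proof of Theorem~\ref{thm:character}]
The group $\Aut(K/k)$ acts on the system $\mathbf K$ by transport of structure, preserving the augmentation. It therefore acts on the torsor $\cT(\mathbf K)$ by translations, through a homomorphism
$$
\widetilde\chi_K\colon\Aut(K/k)\longrightarrow(k,+).
$$
Fix an additive retraction $k\to\bF_2$, and let $\chi_K$ be the composite.

Let $X$ be a smooth projective model and let $g\in\BBir_k(X)$. Since $g$ is defined at each $x\in X(k)$ and $g^{-1}$ is defined at $g(x)$, the map $g$ is a local isomorphism at all rational points. Let $Y$ be the model obtained from $X$ by twisting the identification $k(X)=K$ by $g$. Then $g$ is the composite of the canonical birational map $X\dashrightarrow Y$ and an isomorphism $Y\to X$, and the pair $X$, $Y$ satisfies the hypothesis of Proposition~\ref{prop:compare}.

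Transport of structure along the isomorphism $Y\to X$, followed by Proposition~\ref{prop:compare}, gives
$$
\lambda_X\circ g_*=g_*\circ\lambda_Y=g_*\circ\lambda_X.
$$
So $g$ acts on $\cT(\mathbf K)$ and on $\cT(\mathbf S)$ by the same translation. By Proposition~\ref{prop:sign}, $\widetilde\chi_K(g)$ lies in $\bF_2$ and equals the parity of $g$ on $X(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
We have $R\Gamma(X,\cO_X)=k$, so $A_K=0$ by \eqref{eq:triangle}. The group $\Aut(K/k)$ acts trivially on the category $\Perf(k)$, and the zero object has a contractible space of automorphisms. So the action on $\mathbf K$ is trivial, and $\widetilde\chi_K=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:acyclic} for $X=\bP^n$ shows that the image of $\sigma_q$ is contained in $\Alt(\bP^n(\bF_q))$. The opposite inclusion is Proposition~\ref{prop:alt}.
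\end{proof}

\end{document}
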